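\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}\newcommand{\E}{\mathbb E}
\newcommand{\B}{\mathcal B}\newcommand{\X}{\mathcal X}\newcommand{\I}{\mathcal I}
\newcommand{\bm}{\mathbf m}\newcommand{\bj}{\mathbf j}\newcommand{\eps}{\varepsilon}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{TA}{Theorem A}\newtheorem*{TB}{Theorem B}\newtheorem*{TC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}
\title[Ill-posedness for mass-critical NLS on tori]{Ill-posedness and non-uniqueness in $L^2$\\ for the mass-critical NLS on $\T^d$, $d\ge3$}
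\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the mass-critical Schr\"odinger equation $i\partial_tu+\Delta u=\pm|u|^{4/d}u$ on the square torus $\T^d$ is ill-posed in $L^2$ for every $d\ge3$. For each $T>0$, a dense set of data (of small mass in the focusing case) has two distinct mass-conserving solutions in $C([0,T],L^2)$. Both are strong limits of solutions with smooth data. Hence the solution map has no continuous extension to any open set of such data, even if an arbitrary loss of regularity is allowed. The proof turns the logarithmic loss in the endpoint Strichartz estimate into a switch, by which an arbitrarily small high-frequency wave decides between two evolutions of the lower frequencies.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Background}
This paper is about the Cauchy problem for the mass-critical nonlinear Schr\"odinger equation (NLS)
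\begin{equation}\label{nls}
\begin{cases}i\partial_tu+\Delta u=\mu|u|^{4/d}u\\ u(0,\cdot)=u_0\end{cases}\qquad(t,x)\in\R\times\T^d,
\end{equation}
where $\T=\R/2\pi\Z$, and $\mu=1$ (defocusing) or $\mu=-1$ (focusing). Unless stated otherwise, $d\ge3$. On $\R^d$ the dilation $u\mapsto\lambda^{d/2}u(\lambda^2t,\lambda x)$ preserves the equation and the $L^2$ norm. Thus $L^2$ is both the critical space and the space of the conserved mass.

Put $m_0=\infty$ if $\mu=1$, and let $m_0=m_0(d)>0$ be a small constant if $\mu=-1$. Let
\[\mathcal O=\{f\in L^2(\T^d):\|f\|_2<m_0\}.\]
Every trigonometric polynomial $\phi\in\mathcal O$ generates a global solution $S\phi$ of \eqref{nls}, bounded in $H^1$. It is the limit of the Galerkin approximations and is unique in a Bourgain space, see Section \ref{pr}.

\begin{definition}[well-posedness]
We call \eqref{nls} well-posed in $L^2$ near $u_*\in\mathcal O$ if, for some $T>0$, the map $S$ extends continuously from an $L^2$ neighbourhood of $u_*$ to $C([0,T],L^2)$. Otherwise we call it ill-posed near $u_*$.
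\end{definition}

The results closest to this question are the following.

\begin{TA}[well-posedness]\
\begin{enumerate}
\item \cite{CW,Do} On $\R^d$, the mass-critical NLS is locally well-posed in $L^2$, and globally so if $\mu=1$.
\item \cite{Bo,HK2,XYZ} For $d=1,2$, \eqref{nls} is locally well-posed in $H^s(\T^d)$ for all $s>0$, and globally so if $\mu=1$.
\item \cite{HTT,KK,Kw} For a wide range of powers $a>4/d$, which includes the energy-critical one, the NLS with nonlinearity $\pm|u|^au$ on $\T^d$ is locally well-posed in its critical Sobolev space.
\end{enumerate}
\end{TA}

\begin{TB}[sharp Strichartz estimate]
Let $k\ge1$, $N\ge2$, and let $f\in L^2(\T^k)$ have Fourier support in $[-N,N]^k$. Then
\begin{equation}\label{str}
\int_{\T^{1+k}}|e^{it\Delta}f|^{2+4/k}\,dx\,dt\le C_k\log N\,\|f\|_2^{2+4/k}.
\end{equation}
\end{TB}
In this generality Theorem B is due to Wei \cite[Theorem 1.2]{Wei}. The case $k=2$ is in \cite{HK1}, the case $k=1$ is in \cite{DFGGL,LY}, and the bound with $N^\sigma$ in place of $\log N$ is in \cite{BD}. Bourgain's example \cite{Bo} shows that the logarithm cannot be removed. It has the following consequences.

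\begin{TC}[instability in $L^2$]\
\begin{enumerate}
\item \cite{Ki} For $d=1,2$, the solution map of \eqref{nls} is not smooth on $L^2$, even for small data.
\item \cite{HK2} For $d=2$, it is not uniformly continuous on bounded subsets of $L^2$.
\end{enumerate}
\end{TC}

Theorem C rules out a contraction argument, but it is compatible with well-posedness. To our knowledge, it was not known for any $d\ge3$ whether \eqref{nls} is well-posed in $L^2$. We show that it is not.

\subsection{Function Spaces}
Let $p=2+4/d$. For $2\le q<p$ we measure solutions in
\[\mathcal Z^q_T=C([0,T],L^2(\T^d))\cap L^q([0,T]\times\T^d).\]
If $q\ge p-1$, then $|u|^{4/d}u$ is integrable for $u\in\mathcal Z^q_T$, and \eqref{nls} makes sense in distributions.

The proof also uses spaces adapted to several widely separated scales. Let $\mathcal G$ be a set of $D$ pairs $(e,l)\in\{0,1,2,\dots\}\times\{1,\dots,d\}$ which contains all pairs $(0,l)$. Let $L\ge2$ be an integer and let $\mathbf e_l$ be the coordinate vectors. For $\kappa\in\Z^{\mathcal G}$ and $k\in\Z^d$ put
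\[A\kappa=\sum_{(e,l)\in\mathcal G}\kappa_{e,l}L^e\mathbf e_l,\qquad |k|_A=\min\{|\kappa|_\infty:A\kappa=k\},\qquad B_M=\{k:|k|_A\le M\}.\]
Let $P_M$ be the Fourier projection onto $B_M$, with $M\ge1$ dyadic, and let $P_\infty$ be the identity. We set
\[\|f\|_{\B^s}=\|f\|_2+\sup_MM^s\|(1-P_M)f\|_2,\qquad0<s<1.\]
Then $\|f\|_{\B^s}\lesssim\|f\|_{H^1}$. Unless another choice is specified, $\mathcal G$ consists of the pairs $(0,l)$ only, so that $B_M$ is a cube.

\subsection{Main Results}
\begin{theorem}\label{mt}
Let $d\ge3$ and $T>0$. There is a dense set of $u_0\in\mathcal O$ with the following property. There exist two sequences of trigonometric polynomials $\phi_n^+$ and $\phi_n^-$, both converging to $u_0$ in $L^2$, such that
\[S\phi_n^\pm\to u^\pm\quad\text{in }\mathcal Z^q_T\text{ for every }2\le q<p,\qquad\text{and}\qquad u^+\ne u^-.\]
In particular, $u^+$ and $u^-$ are distinct distributional solutions of \eqref{nls} in $C([0,T],L^2)$ with the same datum, and both conserve mass.
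\end{theorem}

\begin{corollary}\label{cor}
For $d\ge3$, \eqref{nls} is ill-posed in $L^2$ near every point of $\mathcal O$. More precisely, for any $T>0$ and $s\in\R$, the map $S$ has no continuous extension from a non-empty open subset of $\mathcal O$ to $C([0,T],H^s)$.
\end{corollary}

We compare these statements with earlier work.
\begin{itemize}
\item The failure is specific to the torus, by Theorem A(1). It does not occur at the critical regularity of the larger powers in Theorem A(3).
\item Unlike Theorem C, the corollary denies continuity itself, and it does so for arbitrarily small data and times. Norm inflation cannot be the cause, since mass is conserved.
\item Christ \cite{Ch} constructed non-unique generalized solutions of the cubic NLS on $\T$ in $C_tH^s$, $s<0$. Our solutions lie in $L^2$, have an integrable nonlinearity, and are strong limits of exact solutions with smooth data.
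\end{itemize}

\subsection{Comments on the Proof}
Write $F(z)=|z|^{4/d}z$.
\begin{enumerate}
\item[--] A rapidly oscillating perturbation acts on the low frequencies through the distribution of its values. It replaces $F(u)$ by $\E F(u+\xi)$ for a random variable $\xi$, which we call the background. For the cubic equation this effect underlies the instability below $L^2$ in \cite{CCT,Mo}. Our averaging is a form of the multiphase geometric optics of \cite{CDS}.
\item[--] Two different backgrounds give two different solutions. We build a switch, that is, a single oscillating wave whose distribution moves almost instantly to either background. The choice is made by a much smaller background.
\item[--] The speed of the switch comes from the logarithm in \eqref{str}. A periodized Gaussian of width $1/N$ has a nonlinear phase rotation proportional to $\log N$. For $d=2$ this was used by Herr and Kwak \cite{HK2}; see also \cite{FGH}. We spread the mass over many copies of this wave. This turns the rotation speed into a free parameter $\Lambda$, which stays fixed as $N\to\infty$.
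\item[--] In this limit the switch is a pendulum with two unstable equilibria of equal height, which represent the two backgrounds. A shooting argument gives one initial state that comes to rest at either of them, according to the smaller background. Here it is essential that $F$ is not a polynomial, see Lemma \ref{start}.
\item[--] The smaller background is then replaced by a second switch, and so on, so that the choice is made at infinite frequency. Non-uniqueness by transfer down an infinite sequence of scales appears, with other mechanisms, in \cite{Ch} and in the work of Coiculescu and Palasek \cite{CP}.
\end{enumerate}

\subsection{Further Remarks}
\begin{remark}
The sharp form of \eqref{str} is needed only in Lemma \ref{hyp}. Elsewhere the estimate of \cite{BD} is enough.
\end{remark}
\begin{remark}
The method gives nothing for $d=1,2$, where $F$ is a polynomial. It also uses the time periodicity of the linear flow, so we make no claim for irrational tori.
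\end{remark}

Section \ref{pr} contains the local theory. In Section \ref{ki} we show that a certain coupled system is a limit of NLS. Section \ref{pf} constructs the switch and proves Theorem \ref{mt}. The Appendix treats the periodized Gaussian.

\section{Preliminaries}\label{pr}
\noindent\textbf{Notations.} Tori carry normalized measure. We write
\[a=4/d,\qquad\beta=\min(a,1),\qquad F(z)=|z|^az,\qquad W(z)=\tfrac2p|z|^p.\]
Then $p=2+a$, $\partial_{\bar z}W=F$, and $2a<p<4$. A complex random variable is \emph{circular} if its law is invariant under rotations. A standard Gaussian is circular with second moment $1$. The symbol $\E$ never includes integration in $x$. When we speak of the law of $f+\xi$ for a function $f$ on $\T^d$, the point $x$ is uniform and independent of $\xi$.

For $\mu=-1$ we choose $m_0$ so that $2^p\int W(f)\le\frac12\|f\|_{H^1}^2$ on $\mathcal O$. This is possible by the Gagliardo--Nirenberg inequality. For both signs, $\|\nabla f\|_2^2+\mu\E\int W(f+\xi)$ then controls $\|f\|_{H^1}$ in terms of $\|f\|_2$ and $\|\xi\|_p$.

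\begin{lemma}\label{gap}
Let $\sigma>0$. If $\widehat f$ is supported in a translate of $B_M$, then $\|e^{it\Delta}f\|_{L^p(\T^{1+d})}\lesssim_{\sigma,\mathcal G}M^\sigma\|f\|_2$, uniformly in $L$.
\end{lemma}
\begin{proof}
By Galilean invariance we may assume that the support lies in $B_M$. We induct on the largest exponent $e$ in $\mathcal G$. If $e=0$ or $L\le M^{D+2}$, then $B_M$ lies in a cube of side $O(M^C)$, and \eqref{str} applies.

Otherwise split $u=e^{it\Delta}f$ as $\sum_{|n|_\infty\le M}u_n$, where the $u_n$ have disjoint spectra contained in $L^en+B_M'$, and $B_M'$ is defined with the smaller exponents. For $(s,y)\in[0,2\pi]^{1+d}$,
\[u(t+L^{-2e}s,\,x+L^{-e}y)=\sum_ne^{in\cdot y-i|n|^2s}u_n(t,x)+O(M^{2+D/2}L^{-1}\|f\|_2).\]
Take the $L^p$ norm in $(s,y)$, using \eqref{str}, and then in $(t,x)$, using Minkowski's inequality. This gives $\|u\|_p\lesssim M^{\sigma/2}(\sum_n\|u_n\|_p^2)^{1/2}+\|f\|_2$. Now apply the induction hypothesis to each $u_n$.
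\end{proof}

A \emph{background} is a bounded measurable map $t\mapsto\xi(t)\in L^p(\Omega)$, where $\Omega$ is a probability space. For $M\le\infty$ we consider
\begin{equation}\label{bg}
i\partial_tu+\Delta u=\mu P_M\,\E F(u+\xi(t)),\qquad u=P_Mu.
\end{equation}
Only the law of each $\xi(t)$ matters here.

\begin{lemma}\label{stab}
Equation \eqref{bg} has a local solution for every datum in $\B^{1/2}$, unique in the Bourgain space used below. Given $T,R>0$, there are $c,C>0$, depending on $\mathcal G$ but not on $L$, such that the following holds. Let $\xi,\xi'$ be backgrounds bounded by $R$ in $L^p(\Omega)$. Let $u'$ solve \eqref{bg} for $(\xi',M')$ on $[0,T]$, with $\sup_t\|u'\|_{\B^{1/2}}\le R$. Let $u$ be a local solution for $(\xi,M)$ with $\|u(0)\|_{\B^{1/2}}\le R$, and put
\[\delta(t)=\|u(0)-u'(0)\|_2+\|\xi-\xi'\|_{L^2([0,t]\times\Omega)}+\min(M,M')^{-1/2}.\]
Suppose that $\delta(T)\le c$, or that $u$ exists on $[0,T]$ with $\sup_t\|u\|_{\B^{1/2}}\le R$. Then $u$ exists on $[0,T]$, and
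\[\|u(t)-u'(t)\|_2\le C\delta(t),\qquad\|u-u'\|_{L^p([0,T]\times\T^d)}\le C\delta(T)^{1/2}.\]
\end{lemma}
\begin{proof}
We treat the linearized nonlinearity as a potential and use Galilean invariance, as in \cite{KK}. Since $B_M$ is the image of a cube, $B_{\lambda M}$ is covered by $O_\lambda(1)$ translates of $B_{M/2}$.

\emph{Step 1: spaces.} Let $\|u\|_{\X^b}=\|e^{-it\Delta}u\|_{H^b(\R,L^2)}$, and define $\|u\|_{s,b}$ like the $\B^s$ norm with $\X^b$ in place of $L^2$. Fix $\sigma=\beta/20$. Let $u$ have spectrum in a translate of $B_M$. For $b>1/2$, Lemma \ref{gap} bounds $\|u\|_p$ by $CM^{\sigma/2}\|u\|_{\X^b}$, and $\|u\|_\infty\lesssim M^{D/2}\|u\|_{\X^b}$. Interpolating these bounds with $\X^0=L^2$, we find $b_0\in[\frac25,\frac12)$ such that
\begin{equation}\label{xb}
\|u\|_{L^p([0,1]\times\T^d)}\lesssim M^\sigma\|u\|_{\X^{b_0}}.
\end{equation}

Let $f_M$ have Fourier coefficients $(1-|k|_A/M)_+$ and put $\Phi_M=|f_M|^2/\|f_M\|_2^2$. This is a probability density with spectrum in $B_{2M}$, and
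\[\int\Phi_M(h)|e^{ik\cdot h}-1|^2dh=\frac{\|\widehat f_M(\cdot-k)-\widehat f_M\|_{\ell^2}^2}{\|\widehat f_M\|_{\ell^2}^2}\lesssim\min\Big(1,\frac{|k|_A}M\Big)^2.\]
The left side equals $2$ for $k\notin B_{2M}$. Writing $u_h=u(\cdot+h)$, we deduce that
\begin{equation}\label{diff}
\|u\|_{s,b}\sim\|u\|_{\X^b}+\sup_MM^s\Big(\int\Phi_M(h)\|u_h-u\|_{\X^b}^2\,dh\Big)^{1/2}.
\end{equation}

\emph{Step 2: the nonlinear estimate.} Let $\mathcal N(z)=\mathbf 1_{[0,1]}(t)\,\E F(z+\xi(t))$. Its real differential satisfies
\[|D\mathcal N(z)|\lesssim\langle z\rangle^a,\qquad|D\mathcal N(z)-D\mathcal N(z')|\lesssim(\langle z\rangle+\langle z'\rangle)^{a-\beta}|z-z'|^\beta.\]
Let $u,v$ be bounded for $\|\cdot\|_{1/4,b_0}$. Write $\mathcal N(u)-\mathcal N(v)=V(u-v)$, where $V=\int_0^1D\mathcal N(v+\lambda(u-v))\,d\lambda$. By H\"older's inequality, $\|V\|_{p/a}\lesssim1$ and $\|V_h-V\|_{p/a}\lesssim(\|u_h-u\|_p+\|v_h-v\|_p)^\beta$. By \eqref{xb},
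\[\int\Phi_M(h)\|u_h-u\|_p\,dh\lesssim\sum_{M_1}M_1^{\sigma-1/4}\min(1,M_1/M)\lesssim M^{-1/8}.\]
Hence $\|V-\Phi_M*V\|_{p/a}\lesssim M^{-\beta/8}$. So $V=\sum_MV_M$, where $V_M$ has spectrum in $B_{2M}$ and $\|V_M\|_{p/a}\lesssim M^{-\beta/8}$.

A maximal $M$-separated set for $|\cdot|_A$ gives a partition of $\Z^d$ into sets $U$, each inside a translate of $B_M$, such that each $\pm U+B_{2M}$ meets $O(1)$ of them. Duality, H\"older's inequality and \eqref{xb} now give $\|V_Mw\|_{\X^{-b_0}}\lesssim M^{2\sigma-\beta/8}\|w\|_{\X^{b_0}}$. Summing in $M$,
\begin{equation}\label{lip}
\|\mathcal N(u)-\mathcal N(v)\|_{\X^{-b_0}}\le C\big(\|u\|_{1/4,b_0},\|v\|_{1/4,b_0}\big)\|u-v\|_{\X^{b_0}}.
\end{equation}
Taking $v=0$ and $v=u_h$ and using \eqref{diff}, we get $\|\mathcal N(u)\|_{s,-b_0}\le C(\|u\|_{1/4,b_0})(1+\|u\|_{s,b_0})$ for $s=\frac14,\frac12$.

\emph{Step 3: iteration.} Fix $\frac12<b<1-b_0$. On an interval of length $t_0$ the Duhamel operator maps $\X^{-b_0}$ to $\X^b$ with norm $O(t_0^{1-b-b_0})$, see \cite[Lemma 2.1]{GTV}. We obtain a contraction on a ball for $\|\cdot\|_{1/4,b}$ with the metric of $\X^b$. The time $t_0$ depends only on $R$ and $\|u(0)\|_{\B^{1/4}}$, and $\|u\|_{1/2,b}\lesssim1+\|u(0)\|_{\B^{1/2}}$.

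Let $\mathcal N'$ correspond to $\xi'$. The equation for $u-u'$ contains two terms not covered by \eqref{lip}. The first, $(P_M-P_{M'})\mathcal N'(u')$, is $O(\min(M,M')^{-1/2})$ in $\X^{-b_0}$. The second is $P_M(\mathcal N-\mathcal N')(u')$. Since $2a<p$,
\[|(\mathcal N-\mathcal N')(u')|\lesssim\langle u'\rangle^a\|\xi(t)-\xi'(t)\|_{L^2(\Omega)}.\]
As $a/p\le\frac25$, this is $O(\|\xi-\xi'\|_{L^2_tL^2(\Omega)})$ in $L^{10/9}_tL^2_x\subset\X^{-b_0}$.

So on each time step the bounds for $\|u\|_{\B^{1/2}}$ and for $\|u-u'\|_2/\delta(t)$ grow by a fixed factor. If $\delta(T)$ is small, the inequality $\|f\|_{\B^{1/4}}^2\lesssim\|f\|_2\|f\|_{\B^{1/2}}$ keeps $\|u-u'\|_{\B^{1/4}}\le1$, so the steps have a fixed length and reach $T$. The same interpolation and \eqref{xb} give the $L^p$ bound.
\end{proof}

Let $\eta\in L^p(\Omega)$ be circular and independent of time, and let $\phi\in\mathcal O$ be a trigonometric polynomial. For $\xi=\eta$ and $M<\infty$, \eqref{bg} conserves $\|u\|_2$ and $\|\nabla u\|_2^2+\mu\E\int W(u+\eta)$. By Lemma \ref{stab}, its solutions converge as $M\to\infty$ to a global solution $S_\eta\phi$, which conserves mass and is bounded in $H^1$. By uniqueness, it is also the solution given by the lemma for any other $\mathcal G$. We put $S=S_0$.

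Finally we introduce the periodized Gaussian. For a large integer $N$ let
\[\theta(\tau,y)=c_N\sum_{|n|\le N^2}e^{-n^2/2N^2}e^{iny-in^2\tau},\qquad\|\theta(\tau)\|_{L^2(\T)}=1,\]
with $c_N>0$. Put $\Theta(\tau)=\|\theta(\tau)\|_\infty\ge1$, $\vartheta(\tau,y)=\prod_{l=1}^d\theta(\tau,y_l)$ and $\lambda_N=\int_{\T^{1+d}}|\vartheta|^p$. The next lemma is proved in the Appendix.

\begin{lemma}\label{theta}
We have $|\{\Theta>\lambda\}|\lesssim\lambda^{-4}$, $\lambda_N\sim\log N$, and
\[\Big\|\int_\T e^{-i\tau\Delta}F(\vartheta(\tau))\,d\tau-\lambda_N\vartheta(0)\Big\|_{L^2(\T^d)}=o(\log N).\]
\end{lemma}

\section{Key Ingredient}\label{ki}
\subsection{A limit system}
Let $G_{l,m}$, for $1\le l\le d$ and $1\le m\le5$, be independent. They are standard Gaussians for $m\le3$ and uniform on the unit circle for $m=4,5$. For $\bm\in\{1,\dots,5\}^d$ put $G_\bm=\prod_lG_{l,m_l}$. These products are orthonormal. Write $Z\cdot G=\sum_\bm Z_\bm G_\bm$ and $\mathcal C=\{1,2\}^d$. Let $\Lambda>0$, and let $\eta\in L^p(\Omega)$ be circular and independent of $G$. The \emph{limit system} is
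\begin{equation}\label{lim}
\begin{cases}
i\partial_tu+\Delta u=\mu\,\E F(u+Z\cdot G+\eta),\\
i\dot Z_\bm=\mu\,\E\int F(u+Z\cdot G+\eta)\overline{G_\bm}\,dx+\mu\Lambda\mathbf 1_{\mathcal C}(\bm)F(Z_\bm),
\end{cases}
\end{equation}
with data $(\phi,Z^0)$, where $\phi\in\mathcal O$ is a trigonometric polynomial.

Truncating the first equation by $P_M$ gives a Hamiltonian ODE. It conserves $\|u\|_2$, $|Z|$ and
\begin{equation}\label{en}
\|\nabla u\|_2^2+\mu\,\E\int W(u+Z\cdot G+\eta)\,dx+\mu\Lambda\sum_{\bm\in\mathcal C}W(Z_\bm),
\end{equation}
so $u$ is bounded in $H^1$. Since $2a<p$, the right side of the second equation is Lipschitz for the norm $\|u\|_2+|Z|+\|\eta\|_2$, as long as $\|u\|_p+|Z|+\|\eta\|_p$ is bounded. By Lemma \ref{stab} and Gronwall's inequality, the truncations converge to a global solution $(u^\eta,Z^\eta)$ of \eqref{lim}, which depends continuously on $(Z^0,\eta)$.

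The next result says that the part $Z\cdot G$ of the background can be replaced by actual oscillations.

\begin{proposition}\label{real}
Let $\|\phi\|_2+|Z^0|<m_0$, $T>0$ and $2\le q<p$. Let $\mathcal K\subset L^p(\Omega)$ be a compact set of circular variables. There are trigonometric polynomials $\phi_k$ with $\|\phi_k-\phi\|_2=|Z^0|$ such that:
\begin{enumerate}
\item $\limsup_k\sup_{\eta\in\mathcal K}\|S_\eta\phi_k-u^\eta\|_{\mathcal Z_T^q}\le C|Z^0|$, where $C$ depends only on $d$ and $T$;
\item for each $\chi\in L^2$, $\langle S_\eta\phi_k(t)-u^\eta(t),\chi\rangle\to0$ uniformly in $t\in[0,T]$ and $\eta\in\mathcal K$;
\item the law of $\phi_k$ converges weakly to the law of $\phi+Z^0\cdot G$.
\end{enumerate}
\end{proposition}

\subsection{Estimates on the building blocks}
Let $K=\lceil(\lambda_N/\Lambda)^{1/2}\rceil$, so that $K^2\sim\log N$ and $K^{-2}\lambda_N\to\Lambda$. In this section, implicit constants may depend on $\Lambda$, and $o(1)$ refers to $N\to\infty$, uniformly in $M\ge N^2$.

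Let $\I$ be the disjoint union of $\I_1,\dots,\I_5$, where $\I_1,\I_2,\I_3$ have $K$ elements each and $\I_4,\I_5$ have one. Let $\tau$, $y_{l,j}$ and $\alpha_{l,j}$, for $l\le d$ and $j\in\I$, be independent and uniform on $\T$, and independent of $\eta$. Put $f_j=K^{-1/2}\theta$ for $j\in\I_1\cup\I_2$, and $f_j=(\#\I_m)^{-1/2}$ for $j\in\I_m$, $m\ge3$. Define
\[Y_{l,m}=\sum_{j\in\I_m}e^{i\alpha_{l,j}}f_j(\tau,y_{l,j}),\qquad X_\bm=\prod_{l=1}^dY_{l,m_l}.\]
The $X_\bm$ are orthonormal. They lie in the span $\mathcal H_M$ of the characters
\[\chi_{\bj,n}=e^{-i|n|^2\tau}\prod_{l=1}^de^{i\alpha_{l,j_l}+in_ly_{l,j_l}},\qquad\bj\in\I^d,\quad|n|_\infty\le M.\]
We write $w=\sum w_{\bj,n}\chi_{\bj,n}$ for $w\in\mathcal H_M$. We call $w$ \emph{symmetric} if it does not depend on $y_{l,j}$ for $j\notin\I_1\cup\I_2$, and is invariant under permutations of $\I_1$ and of $\I_2$ in each direction $l$ separately. Each $X_\bm$ is symmetric.

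\begin{lemma}\label{hyp}
If $w\in\mathcal H_M$ is symmetric and $\sum|n|^2|w_{\bj,n}|^2\lesssim N^2$, then $\|w\|_p\lesssim\|w\|_2+o(1)$.
\end{lemma}
\begin{proof}
By \eqref{str}, the part of $w$ with $|n|_\infty>N^2$ has $L^p$ norm $O(K^d\sum_{M_1\ge N^2}NM_1^{-1}\log M_1)=o(1)$. So assume $|n|_\infty\le N^2$. For independent centred variables in a Hilbert space, Rosenthal's inequality (see \cite{Pi}) reads
\[\E\Big\|\sum\xi_j\Big\|^p\lesssim\Big(\sum\E\|\xi_j\|^2\Big)^{p/2}+\sum\E\|\xi_j\|^p.\]
We apply it for fixed $\tau$ in the directions $l=1,\dots,d$ in turn, and obtain
\[\|w\|_p^p\lesssim\sum_{\Sigma\subset\{1,\dots,d\}}\ \sum_{\bj\in\I^\Sigma}\iint\|w_\bj(\tau,y)\|^p\,dy\,d\tau.\]
Here $w_\bj$ is the coefficient of $\prod_{l\in\Sigma}e^{i\alpha_{l,j_l}}$, $y=(y_{l,j_l})_{l\in\Sigma}$, and $\|\cdot\|$ is the $L^2$ norm in the variables of the other directions.

Let $k$ be the number of $l\in\Sigma$ with $j_l\in\I_1\cup\I_2$. Up to a unitary factor, $w_\bj$ is a vector-valued free solution on $\T^k$. Interpolating \eqref{str} with $L^2$ and using Minkowski's inequality, the integral is $O((\log N)^{k/d}\|w_\bj\|_2^p)$. By symmetry, $\|w_\bj\|_2^a\le K^{-2k/d}\|w\|_2^a$. It remains to use $K^2\sim\log N$ and $\sum_\bj\|w_\bj\|_2^2=\|w\|_2^2$.
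\end{proof}

\begin{lemma}\label{res}
The vector $X$ converges in law to $G$. Let $\mathcal F(z)=\E F(z+\zeta)$ and
\[b_\bm=\E\big[\mathcal F(Z\cdot G)\overline{G_\bm}\big]+\Lambda\mathbf 1_{\mathcal C}(\bm)F(Z_\bm).\]
Then, uniformly for bounded $\|\zeta\|_p$ and $|Z|$,
\[\big|\E\big[(\mathcal F(Z\cdot X)-b\cdot X)\bar w\big]\big|\le o(1)\|w\|_p\qquad\text{for all }w\in\mathcal H_M.\]
\end{lemma}
\begin{proof}
Let $\E_\tau$ be the expectation for fixed $\tau$. Neither $\E_\tau|w|^2$ nor $\E_\tau[X_\bm\bar w]$ depends on $\tau$. For a large constant $C_0$, split the range of $\tau$ into
\[T_1=\{\Theta\le K^{1/4}\},\qquad T_2=\{K^{1/4}<\Theta\le K^{C_0}\},\qquad T_3=\{\Theta>K^{C_0}\}.\]
By Lemma \ref{theta}, $|T_2\cup T_3|\lesssim K^{-1}$ and $\int_{T_1\cup T_2}\Theta^4\lesssim\log K$.

\emph{The set $T_1$.} Here $|f_j|\le K^{-1/4}$ for $j\in\I_1\cup\I_2\cup\I_3$. By the central limit theorem, the conditional law and moments of $Y=(Y_{l,m})$ converge to those of $(G_{l,m})$, uniformly on $T_1$. In particular $X\to G$ in law.

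Let $P$ be a polynomial in $Y,\bar Y$. We claim that, for fixed $\tau\in T_1$, the orthogonal projection of $P(Y)$ onto the closed span of all $\chi_{\bj,n}$ is
\begin{equation}\label{proj}
\sum_\bm\E[P(G)\overline{G_\bm}]X_\bm+o(1)\quad\text{in }L^2.
\end{equation}
For a monomial the projection factorizes over $l$, so we may consider one direction and drop $l$. The coefficient of $e^{i\alpha_j}$ in the projection is $\E_\tau[P(Y)e^{-i\alpha_j}\,|\,y_j]$. If $j\in\I_m$ with $m\le3$, Taylor expansion in the single summand $e^{i\alpha_j}f_j$ shows that this equals $f_j\,(\E\,\partial_mP(G)+o(1))$. Gaussian integration by parts gives $\E\,\partial_mP(G)=\E[P(G)\overline{G_m}]$. If $m\ge4$, the coefficient is $\E_\tau[P(Y)\overline{Y_m}]$, which converges. This proves \eqref{proj}.

The functions $Y\mapsto\mathcal F(Z\cdot X)$ are equicontinuous and have uniform polynomial growth. They can therefore be approximated, in $L^2$ of the limit law, by finitely many polynomials. So \eqref{proj} holds for them too, uniformly. This accounts for the first term of $b_\bm$.

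\emph{The set $T_2$.} We have $\E_\tau|Y_{l,m}|^2=1$ and $\E_\tau|Y_{l,m}|^4\le2+\Theta^2/K$. Since $da/2=2$, H\"older's inequality gives $\E_\tau|X_\bm|^p\le(2+\Theta^2/K)^2$. The integral of this over $T_2$ is $O(K^{-1}+K^{-2}\log K)$. Hence $T_2$ contributes $o(1)\|w\|_p$.

\emph{The set $T_3$.} Expand $Z\cdot X=\sum_{\bj\in\I^d}\xi_\bj$, where $\xi_\bj=Z_\bm\prod_le^{i\alpha_{l,j_l}}f_{j_l}$ and $j_l\in\I_{m_l}$. Singling out the largest summand, we see that
\[\Big|\mathcal F(Z\cdot X)-\sum_\bj F(\xi_\bj)\Big|\lesssim\langle Z\cdot X\rangle^a+K^C\sum_{\bj\ne\bj'}|\xi_\bj|^a|\xi_{\bj'}|.\]
Now $\||f_j|^{1+a}\|_2\le\Theta^a$, $\||f_j|^a\|_2\le\Theta^{a-\beta}$ and $da=4$. Two distinct multi-indices involve independent variables in at least one direction. So for fixed $\tau$ the right side has $L^2$ norm $O(K^C\Theta^{4-\beta})$. The same bound holds for the terms $F(\xi_\bj)$ with $\bm\notin\mathcal C$, which have a constant factor. Since $\int_{T_3}\Theta^{4-\beta}\lesssim K^{-\beta C_0}$, all these terms are negligible for $C_0$ large.

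For $\bm\in\mathcal C$ we have
\[F(\xi_\bj)=K^{-2}F(Z_\bm)\,K^{-d/2}e^{i\sum_l\alpha_{l,j_l}}F(\vartheta)\big(\tau,(y_{l,j_l})_l\big).\]
These functions are orthogonal, and $\|F(\vartheta(\tau))\|_2\le\Theta^4$. Extending the integral from $T_3$ to $\T$ therefore costs $O(K^{-2}\log K)\|w\|_2$. By Lemma \ref{theta}, the projection of their sum onto $\mathcal H_M$ is $K^{-2}\lambda_N\sum_{\bm\in\mathcal C}F(Z_\bm)X_\bm+o(1)$. This is the second term of $b_\bm$.
\end{proof}

\subsection{Proof of Proposition \ref{real}}
We pass through the finite-dimensional \emph{resonant system}
\begin{equation}\label{rs}
i\partial_t\tilde u+\Delta\tilde u=\mu P_M\E F(\tilde u+v+\eta),\qquad i\partial_tv=\mu\Pi_M\,\E_\eta\!\int F(\tilde u+v+\eta)\,dx,
\end{equation}
with data $(\phi,Z^0\cdot X)$. Here $\Pi_M$ is the projection onto $\mathcal H_M$, and $\E_\eta$ averages over $\eta$ only.

\smallskip
\emph{Step 1: from \eqref{rs} to \eqref{lim}.} The system \eqref{rs} is Hamiltonian. It is invariant under the translations of $\tau$, $y_{l,j}$, $\alpha_{l,j}$, and under permutations of the indices. Hence $v$ stays symmetric, and the quantities
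\[\|\tilde u\|_2,\qquad\|v\|_2,\qquad\sum|n|^2|v_{\bj,n}|^2,\qquad\|\nabla\tilde u\|_2^2+\mu\E\int W(\tilde u+v+\eta)\]
are conserved. Lemma \ref{hyp} gives $\|v\|_p\lesssim1$, and then $\|\tilde u\|_{H^1}\lesssim1$, uniformly in $N$, $M$ and $\eta\in\mathcal K$.

Let $(u,Z)=(u^\eta,Z^\eta)$ and $w=v-Z\cdot X$. By Lemma \ref{res} with $\zeta=u(t)+\eta$,
\[\frac d{dt}\|w\|_2^2\le2\,\E\int|F(\tilde u+v+\eta)-F(u+Z\cdot X+\eta)|\,|w|\,dx+o(1).\]
By H\"older's inequality and $2a<p$, the integral is $O(\|w\|_p^2+\|\tilde u-u\|_2\|w\|_2)$. So Lemma \ref{hyp} gives
\[\frac d{dt}\|w\|_2^2\lesssim\|w\|_2^2+\|\tilde u-u\|_2^2+o(1).\]
Since $X\to G$ in law and the second moments agree, we can couple them so that $\|X-G\|_2\to0$. Lemma \ref{stab} then gives $\|\tilde u(t)-u(t)\|_2^2\lesssim\int_0^t\|w\|_2^2+o(1)$. By Gronwall's inequality and Lemmas \ref{stab} and \ref{hyp},
\begin{equation}\label{s1}
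\sup_t\|v-Z\cdot X\|_p+\|\tilde u-u\|_{\mathcal Z^q_T}=o(1).
\end{equation}
Also $X$ is bounded in $L^p$ and $q<p$, so $\|X-G\|_q\to0$. Therefore
\begin{equation}\label{vq}
\|v(t)\|_q\le\|Z\cdot G\|_4+o(1)\le C_d|Z^0|+o(1).
\end{equation}

\emph{Step 2: the data.} Choose $\tau^0$ with $\Theta(\tau^0)\lesssim1$. Then choose $y_j^0\in\T$ such that, for $m=1,2$,
\[\int_\T\Big|\frac1K\sum_{j\in\I_m}|\theta(\tau^0,y+y_j^0)|^2-1\Big|^2dy\lesssim\frac1K.\]
This is possible because the bound holds on average over the $y^0_j$. Let $e_{l,j}$ be distinct elements of $\{3,9,27,\dots\}$. Let $\phi_L(x)$ be $\phi(x)+Z^0\cdot X$ evaluated at
\[\tau=\tau^0,\qquad y_{l,j}=y_j^0+Lx_l,\qquad\alpha_{l,j}=L^{e_{l,j}}x_l.\]
For large $L$ all frequencies are distinct, so $\|\phi_L-\phi\|_2=|Z^0|$. As $L\to\infty$, the angles $x_l$, $Lx_l$ and $L^{e_{l,j}}x_l$ become independent and uniform. Condition on the limits of the $Lx_l$ and apply the central limit theorem. This shows that the law of $\phi_L$ converges to that of $\phi+Z^0\cdot G$ when $L\to\infty$ and then $N\to\infty$.

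\smallskip
\emph{Step 3: averaging.} Fix $N$ and $M$. Let $\mathcal G$ consist of the pairs $(0,l)$, $(1,l)$ and $(e_{l,j},l)$. Write $\kappa=(k,n,\nu)$, so that
\[(A\kappa)_l=k_l+Ln_l+\sum_jL^{e_{l,j}}\nu_{l,j},\qquad|A\kappa|^2=|k|^2+\sum_{e\ge1}Q_e(\kappa)L^e,\]
with integer quadratic forms $Q_e$. For large $L$, the map $A$ is injective on $|\kappa|_\infty\le M$. On a torus with coordinates $(\mathbf x,(\tau_e)_e)$, where $\mathbf x\in\T^{\mathcal G}$, put $\mathsf e_\kappa=\exp(i\kappa\cdot\mathbf x-i\sum Q_e(\kappa)\tau_e)$. The solution of \eqref{bg} for this $\mathcal G$, with background $\eta$ and datum $\phi_L$, has the form
\[U_M(t,x)=\mathcal U\big(t;A^Tx,(L^et)_e\big),\qquad\mathcal U=\sum_{|\kappa|_\infty\le M}c_\kappa(t)\mathsf e_\kappa,\]
where $c(0)$ does not depend on $L$ and
\[i\dot c_\kappa=|k|^2c_\kappa+\mu\int\big[\E F(\mathcal U+\eta)\bar{\mathsf e}_\kappa\big]\big(A^Tx,(L^et)_e\big)\,dx.\]
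The $c_\kappa$ are bounded and Lipschitz uniformly in $L$. Testing on characters shows that $(A^Tx,(L^et)_e)$ equidistributes over every time interval as $L\to\infty$. By the Arzel\`a--Ascoli theorem and uniqueness for ODEs, $c$ converges uniformly to the solution of the averaged system, in which the integral is taken over the whole torus. The same argument applies along convergent sequences of $\eta$, so the convergence is uniform on $\mathcal K$.

We claim that the averaged solution is $\mathcal U=\tilde u+v$. The variables
\[x_l=\mathbf x_{0,l},\quad\tau=\tau^0+\tau_2,\quad y_{l,j}=y^0_j+\mathbf x_{1,l}-2\tau_{1+e_{l,j}},\quad\alpha_{l,j}=\mathbf x_{e_{l,j},l}-\tau_{2e_{l,j}}\]
are independent and uniform. We have $\mathsf e_{(k,0,0)}=e^{ik\cdot x}$. If each $\nu_{l,\cdot}$ is the unit vector at $j_l$, then $\mathsf e_{(0,n,\nu)}$ is a constant multiple of $\chi_{\bj,n}$. So it suffices to show that every other $\mathsf e_\kappa$ is orthogonal to $\E_\eta F(\tilde u+v+\eta)$.

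If $\mathsf e_\kappa$ is not orthogonal to this function, it is a multiple of a character in $(x,\tau,y,\alpha)$. Its exponents on the $\alpha_{l,j}$ are $\nu_{l,j}$, and its exponents $n_{l,j}$ on the $y_{l,j}$ satisfy $\sum_jn_{l,j}=n_l$. Sums of two elements of $\{0,1,3,9,\dots\}$ determine the summands. Comparing the coefficients of the $\tau_e$ therefore gives
\[\nu_{l,j}^2=\nu_{l,j},\qquad\nu_{l,j}\nu_{l,j'}=0\ \ (j\ne j'),\qquad k_l\nu_{l,j}=0,\qquad n_{l,j}=n_l\nu_{l,j}.\]
Moreover $v$ is unchanged by $\alpha_{l,j}\mapsto\alpha_{l,j}+\sigma_l$ when $\sum_l\sigma_l=0$. Hence $\sum_j\nu_{l,j}$ does not depend on $l$. If this sum is $0$, then $\nu=0$ and $n=0$. If it is $1$, then $k=0$ and each $\nu_{l,\cdot}$ is a unit vector. The claim follows.

\smallskip
\emph{Step 4: conclusion.} By Steps 1 and 3, for $L\ge L(N,M)$ we have
\[\|U_M(t)\|_{\B^{1/2}}^2\lesssim\sum(1+|\kappa|_\infty^2)|c_\kappa(t)|^2\lesssim N^2.\]
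This bound does not involve $M$ or $L$. So for large $M$, Lemma \ref{stab} gives $\|S_\eta\phi_L-U_M\|_{\mathcal Z^q_T}\le C_NM^{-1/4}$.

As $L\to\infty$, the difference $U_M-\tilde u$ tends weakly to $0$, uniformly in $t$. Its $L^2$ norm tends to $|Z^0|$. By equidistribution, its space-time $L^q$ norm tends to that of $v$, which is bounded by \eqref{vq}. Together with \eqref{s1} and Step 2, this proves the proposition: choose $N$, then $M$, then $L$ large. \qed

\section{Proof of Theorem \ref{mt}}\label{pf}
Throughout this section $T>0$ and $R_0<m_0$ are fixed.

\subsection{Choice of the perturbation}
Put $G_l^\pm=(G_{l,1}\pm G_{l,2})/\sqrt2$ for $l=1,2$, and $\Gamma=\prod_{l\ge3}G_{l,1}$. Consider the five orthonormal variables
\[\Xi_0=G_{1,3}\prod_{l\ge2}G_{l,5},\quad\Xi_1=\Gamma G_1^+G_2^+,\quad\Xi_2=\Gamma G_1^-G_2^-,\quad\Xi_3=\Gamma G_1^+G_{2,3},\quad\Xi_4=\Gamma G_1^-G_{2,4}.\]
Their factors in the direction $l=2$ are independent and circular. Hence the law of $\sum\zeta_j\Xi_j$ depends only on the $|\zeta_j|$. The variable $\Xi_0$ is a standard Gaussian independent of the other four. For $|s|\le1$ and $|r|\le\frac18$ let
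\[\xi(s,r)=\sqrt{\tfrac{1+s}2}\,\Xi_1+\sqrt{\tfrac{1-s}2}\,\Xi_2+\sqrt{1+r}\,\Xi_3+\sqrt{1-r}\,\Xi_4.\]
The two positions of the switch will be $s=\pm1$. The parameter $r$ will make their energies equal.

Given the factors with $l=2$, the variable $\xi/\Gamma$ is Gaussian with variance $Q=Q^++Q^-$, where
\[Q^+=\big|\sqrt{y_+}\,G_2^++\sqrt{1+r}\,G_{2,3}\big|^2,\quad Q^-=\big|\sqrt{y_-}\,G_2^-+\sqrt{1-r}\,G_{2,4}\big|^2,\quad y_\pm=\tfrac{1\pm s}2.\]
The $k$-th cumulants of $Q^+$ and $Q^-$ are $(k-1)!(y_++1+r)^k$ and $(k-1)!\,y_-^{k-1}(y_-+k(1-r))$. For $r=0$, the third cumulant of $Q$ is thus $16$ at $s=1$ and $10$ at $s=-1$. We obtain $\E|\xi|^{2k}=k!^{d-1}\E Q^k$ and
\begin{equation}\label{mom}
\E Q=3,\qquad\E Q^2=\tfrac12s^2+2rs+c(r),\qquad\E Q^3\big|_{s=-1}^{s=1}=6+O(|r|).
\end{equation}

Let $\rho$ be a law on $\C$ with finite $p$-th moment and $\int|z|^2d\rho\le R_0^2$. For $g,\eps>0$ put
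\[W_g(z)=\E W(z+\sqrt g\,\Xi_0),\qquad\Psi(z)=\int W_g(z+z')\,d\rho(z'),\qquad V(s,r;\rho,g,\eps)=\E\Psi(\eps\xi(s,r)),\]
and
\[\psi_k(\rho,g)=(\partial\bar\partial)^k\Psi(0)=\partial_g^k\int W_g\,d\rho,\qquad\varkappa=\frac{\psi_3}{\psi_2},\qquad\mathsf D=\psi_2\psi_5-\psi_3\psi_4.\]
A function on $\T^d$ in the place of $\rho$ stands for its law.

\subsection{Key Lemmas}
In the next two lemmas the constants depend on $g$ and $R_0$, but not on $\rho$.

\begin{lemma}\label{bal}
There is $\eps_*(g)\in(0,\sqrt g\,]$ such that the following hold for $\eps\le\eps_*(g)$.
\begin{enumerate}
\item $V$ is convex in $s$, $V(\pm1,r)-V(0,r)\sim\eps^4$, and $\operatorname{sgn}(s)\,\partial_sV\sim\eps^4$ for $|s|\ge\frac12$.
\item $V(1,r)-V(-1,r)$ is strictly increasing in $r$. It vanishes at a point
\[r_*(\rho,g,\eps)=-\tfrac12\,3^{d-2}\varkappa(\rho,g)\,\eps^2+O(\eps^4),\qquad|r_*|<\tfrac18.\]
\item $\psi_k$ $(k\ge2)$, $\partial_sV$ and $r_*$ are continuous under weak convergence of $\rho$.
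\end{enumerate}
\end{lemma}
\begin{proof}
Since $p<4$, all derivatives of $W_g$ of order at least four are bounded. Since $p>2$, we have $(\partial\bar\partial)^2W=c_p|z|^{p-4}$ with $c_p>0$. By Jensen's inequality, $\psi_2\ge c_p(R_0^2+g)^{(p-4)/2}$. As $\xi$ is circular, Taylor's formula gives
\begin{equation}\label{exp}
V=\sum_{k=0}^3k!^{d-3}\psi_k\,\eps^{2k}\,\E Q^k+O(\eps^8).
\end{equation}
The remainder divided by $\eps^8$ is a function of the four coefficients of $\xi$ which is even in each and has bounded derivatives. It is therefore a smooth function of their squares, so \eqref{exp} holds in $C^2$ with respect to $(s,r)$. Now (1) and (2) follow from \eqref{mom}.

The Taylor terms of order at most three do not depend on $s$. So $\partial_sV$, like $\psi_k$ for $k\ge2$, is the integral of a bounded Lipschitz function against $\rho$. This and the monotonicity in (2) give (3).
\end{proof}

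\begin{definition}
A triple $(\phi,g,\eps)$ is \emph{admissible} if $\phi$ is a trigonometric polynomial, $\|\phi\|_2+4\sqrt g\le R_0$, $\eps\le\eps_*(g)$, and
\begin{equation}\label{nd}
\mathsf D(\rho_0,g)\ne0,\qquad\varkappa(\rho_1,g)\ne\varkappa(\rho_0,g).
\end{equation}
Here $\rho_s$ is the law of $\phi+\eps\xi(s,r)$ with $r=r_*(\phi,g,\eps)$. The \emph{two solutions} of the triple are
\[S_{\eta^\pm}\phi,\qquad\text{where }\eta^\pm=\sqrt g\,\Xi_0+\eps\xi(\pm1,r).\]
\end{definition}

\begin{lemma}\label{small}
If $|\mathsf D(\phi,g)|\ge c>0$, then \eqref{nd} holds for all $\eps$ below a threshold that depends only on $c$, $g$ and $R_0$.
\end{lemma}
\begin{proof}
Apply \eqref{exp} to $(\partial\bar\partial)^k\Psi$, $k\ge2$, and use $r_*=O(\eps^2)$. With $\psi_k=\psi_k(\phi,g)$, this gives
\[\psi_k(\rho_0,g)=\psi_k+O(\eps^2),\qquad\psi_k(\rho_1,g)-\psi_k(\rho_0,g)=2^{d-4}\eps^4\psi_{k+2}+O(\eps^6).\]
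Hence $\mathsf D(\rho_0,g)=\mathsf D(\phi,g)+O(\eps^2)$ and $\varkappa(\rho_1,g)-\varkappa(\rho_0,g)=2^{d-4}\eps^4\psi_2^{-2}\mathsf D(\phi,g)+O(\eps^6)$.
\end{proof}

\begin{lemma}\label{start}
Let $\phi$ be a trigonometric polynomial with $0<\|\phi\|_2<R_0$. There are admissible triples $(\phi,g,\eps)$ with $g$ arbitrarily small whose two solutions satisfy $\langle u^+(t)-u^-(t),\phi\rangle\ne0$ for all small $t>0$.
\end{lemma}
\begin{proof}
Let $\gamma=p/2$, so that $1<\gamma<2$. We have $W_g(z)=g^\gamma W_1(z/\sqrt g)$, where $W_1(z)=W_1(0)(1+\gamma|z|^2+\cdots)$ is an entire function of $|z|^2$. Hence $\psi_k(\lambda\phi,g)$ is real analytic in $\lambda$ and $g>0$. As $g\to\infty$,
\[\psi_k(\lambda\phi,g)=W_1(0)\,(\gamma)_k\,g^{\gamma-k}\Big(1+(\gamma-k)\frac{\lambda^2\|\phi\|_2^2}g+O(g^{-2})\Big),\]
also after differentiation in $\lambda$. Here $(\gamma)_k=\gamma(\gamma-1)\cdots(\gamma-k+1)$, which is non-zero because $\gamma$ is not an integer. It follows that
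\[g^{7-2\gamma}\,\mathsf D(\phi,g)\to-2W_1(0)^2(\gamma)_2(\gamma)_4\ne0,\qquad g^2\,\partial_\lambda\varkappa(\lambda\phi,g)\big|_{\lambda=1}\to2(2-\gamma)\|\phi\|_2^2\ne0.\]
By analyticity, $\mathsf D$ and $\partial_\lambda\varkappa$ are non-zero outside a discrete set of $g>0$. Fix a small $g$ outside this set. By Lemma \ref{small}, $(\phi,g,\eps)$ is admissible for small $\eps$.

The derivative of $\langle u^+-u^-,\phi\rangle$ at $t=0$ is $-i\mu\langle\E F(\phi+\eta^+)-\E F(\phi+\eta^-),\phi\rangle$. Twice the real part of this inner product is
\[\partial_\lambda\big[V(1,r;\lambda\phi,g,\eps)-V(-1,r;\lambda\phi,g,\eps)\big]_{\lambda=1}=6^{d-2}\eps^6\psi_2\,\partial_\lambda\varkappa+O(\eps^8).\]
Here we applied \eqref{exp} to $\partial_\lambda\Psi$ and inserted $r=r_*(\phi,g,\eps)$. The right side is non-zero for small $\eps$.
\end{proof}

\subsection{The switch}
\begin{proposition}\label{step}
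Let $(\phi,g,\eps)$ be admissible, with solutions $u^\pm=S_{\eta^\pm}\phi$. Let $g'=g/4$, $2\le q<p$, $\chi\in L^2$ and $\delta>0$. Then there is an admissible triple $(\phi',g',\eps')$ with $\|\phi'-\phi\|_2\le2\sqrt g$ whose two solutions can be labelled $v^\pm$ so that
\[\|v^\pm-u^\pm\|_{\mathcal Z^q_T}\le C\sqrt g,\qquad\sup_{0\le t\le T}|\langle v^\pm(t)-u^\pm(t),\chi\rangle|\le\delta.\]
The constant $C$ depends only on $d$ and $T$.
\end{proposition}
\begin{proof}
We choose, in this order, small numbers $\delta_1,\eps',\delta_2$ and a large number $\omega$.

\smallskip
\emph{Step 1: the new backgrounds.} Let $r_0=r_*(\phi,g,\eps)$ and let $r$ range over $\mathcal R=[r_0-\delta_1,r_0+\delta_1]$. Let $\rho_s'(r)$ be the law of $\phi+\eps\xi(s,r)+\sqrt{g-g'}\,\Xi_0$. Then $\psi_k(\rho'_s(r_0),g')=\psi_k(\rho_s,g)$. By \eqref{nd}, for small $\delta_1$ the functions
\begin{equation}\label{nd2}
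\mathsf D(\rho_0'(r),g')\qquad\text{and}\qquad\varkappa(\rho_1'(r),g')-\varkappa(\rho_0'(r),g')
\end{equation}
are bounded away from zero on $\mathcal R$. With independent copies $\Xi_0',\xi'$ of $\Xi_0,\xi$, put
\begin{gather*}
r'(r)=r_*(\rho_0'(r),g',\eps'),\qquad\eta'_\pm(r)=\sqrt{g'}\,\Xi_0'+\eps'\xi'(\pm1,r'(r)),\\
V_\pm(s,r)=\E\int W\big(\phi+\eps\xi(s,r)+\sqrt{g-g'}\,\Xi_0+\eta_\pm'(r)\big)\,dx.
\end{gather*}
Observe that $V_\pm(s,r)=V(\pm1,r'(r);\rho'_s(r),g',\eps')$. So $V_+(s,r)=V_-(s,r)$ exactly when $r_*(\rho_s'(r),g',\eps')=r'(r)$. This holds for $s=0$. For $s=1$ and small $\eps'$ it fails on all of $\mathcal R$, by \eqref{nd2} and Lemma \ref{bal}(2). After exchanging the labels of $\eta'_\pm$ if necessary,
\begin{equation}\label{bar}
V_+(0,r)=V_-(0,r),\qquad V_+(1,r)>V_-(1,r)\qquad(r\in\mathcal R).
\end{equation}
Also $V_\pm\to V(\cdot,\cdot\,;\phi,g,\eps)$ uniformly as $\eps'\to0$.

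\smallskip
\emph{Step 2: reduction to a pendulum.} We claim that \eqref{lim} preserves the form $Z\cdot G=\sum_{j=0}^4\zeta_j\Xi_j$. Use the basis of products in which $G_l^\pm$ replace $G_{l,1},G_{l,2}$ for $l=1,2$. Multiply the factors with $l\ne2$ by arbitrary phases, and adjust the five factors with $l=2$ so that all $\Xi_j$ are unchanged. This preserves the joint law, and any other basis element can be made to change sign. So the first term in the equation for $Z$ has the required form. For the second term, note that $\Xi_0,\Xi_3,\Xi_4$ have no component in $\mathcal C$, while
\[\zeta_1\Xi_1+\zeta_2\Xi_2=\tfrac{\zeta_1+\zeta_2}2\,\Gamma(G_{1,1}G_{2,1}+G_{1,2}G_{2,2})+\tfrac{\zeta_1-\zeta_2}2\,\Gamma(G_{1,1}G_{2,2}+G_{1,2}G_{2,1}).\]
Applying $F$ to each coefficient preserves this form, which proves the claim.

On this subspace, \eqref{en} depends on the phases of the $\zeta_j$ only through $\arg(\zeta_1/\zeta_2)$. So the following conditions, which we impose initially, persist:
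\[|\zeta_0|^2=g-g',\qquad|\zeta_1|^2+|\zeta_2|^2=\eps^2,\qquad|\zeta_3|^2=\eps^2(1+r),\qquad|\zeta_4|^2=\eps^2(1-r).\]
Define $I$, $\varphi$ and $s$ by
\[|\zeta_1\pm\zeta_2|^2=\eps^2(1\pm I),\qquad\varphi=\mu\arg\frac{\zeta_1-\zeta_2}{\zeta_1+\zeta_2},\qquad s=\frac{|\zeta_1|^2-|\zeta_2|^2}{\eps^2}=\sqrt{1-I^2}\cos\varphi.\]
Then $Z\cdot G$ has the law of $\sqrt{g-g'}\,\Xi_0+\eps\xi(s,r)$. Take $\eta=\eta'_\pm(r)$. The equation for $Z$ becomes
\begin{equation}\label{ham}
\dot\varphi=\partial_I\mathsf h,\qquad\dot I=-\partial_\varphi\mathsf h,\qquad\mathsf h=\omega^2H(I)+\mathcal V_t(s).
\end{equation}
Here $H(I)=c[(1+I)^{p/2}+(1-I)^{p/2}]$ is normalized by $H''(0)=1$, and $\omega^2$ is a fixed positive multiple of $\Lambda\eps^a$. Further, $\mathcal V_t(s)=2\eps^{-2}V(s,r;\rho(t),g,\eps)$, where $\rho(t)$ is the law of $u(t)+\eta-\sqrt{g'}\,\Xi_0'$. By conservation of mass, Lemma \ref{bal}(1) applies to $\mathcal V_t$ at all times.

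Put $J=\omega I$, and let a prime on $\varphi$, $J$ denote the derivative in $\sigma=\omega t$. As long as $J$ is bounded,
\begin{equation}\label{pend}
\varphi'=J\big(1+O(\omega^{-2})\big),\qquad J'=\sqrt{1-I^2}\;\partial_s\mathcal V_t(s)\sin\varphi.
\end{equation}
In that case \eqref{en} also bounds $u$ in $H^1$, and so $\partial_tu$ in $H^{-1}$, uniformly in $\omega$. Hence $\|u(t)-\phi\|_2\lesssim t^{1/2}$. Start from $\varphi=-\pi/2$ and $J=J_0>0$, so that $s(0)=0$. As $\omega\to\infty$, the solution converges on bounded $\sigma$-intervals, uniformly in the parameters, to the pendulum with conserved energy
\begin{equation}\label{frozen}
\tfrac12J^2+2\eps^{-2}V_\pm(\cos\varphi,r).
\end{equation}

\emph{Step 3: shooting.} We want the same initial state to settle at $\varphi_+=0$ under $\eta'_+$, and at $\varphi_-=\pi$ under $\eta'_-$. The excess energies of \eqref{frozen} over these targets are
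\[h_\pm=\tfrac12J_0^2-2\eps^{-2}\big(V_\pm(\pm1,r)-V_\pm(0,r)\big).\]
We use $(h_+,r)\in[-\delta_2,\delta_2]\times\mathcal R$ as parameters in place of $(J_0,r)$. By \eqref{bar},
\[h_-=h_++2\eps^{-2}\big(V_+(1,r)-V_-(-1,r)\big).\]
Let $\eps'$ and then $\delta_2$ be small. By Lemma \ref{bal}(2), $|h_\pm|\lesssim\delta_1$, and $h_-$ is negative for $r=r_0-\delta_1$ and positive for $r=r_0+\delta_1$. By \eqref{bar}, the pendulum with the sign $-$ has enough energy to pass $\varphi=0$, for all values of the parameters.

Since $\delta_1$ is small, Lemma \ref{bal}(1) now shows that each pendulum \eqref{frozen} reaches $\varphi_\pm-\pi/4$ in bounded time, with $J$ bounded below along the way. The same holds for \eqref{pend} when $\omega$ is large. In the window $\varphi_\pm-\pi/4\le\varphi\le\varphi_\pm$ we have $|s|\ge\frac12$. So there, at all times,
\begin{equation}\label{win}
\varphi'\sim J,\qquad-J'\sim\varphi_\pm-\varphi.
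\end{equation}

Stop the solution at the first time when $J=0$, or $\varphi=\varphi_\pm$, or $t=T$. By \eqref{win}, once it has entered the window it stays there until it is stopped, and $J$ decreases. Let $f_\pm$ be the value of $J-(\varphi_\pm-\varphi)$ at the stopping time. The point $(\varphi,J)=(\varphi_\pm,0)$ is an equilibrium, so it is never reached. By \eqref{win}, the lines $J=0$ and $\varphi=\varphi_\pm$ are thus met transversally. Hence $f_\pm$ is continuous in the parameters.

Where $h_\pm$ is bounded away from zero, the pendulum \eqref{frozen} is stopped in bounded time. It crosses $\varphi_\pm$ if $h_\pm>0$ and turns back if $h_\pm<0$. So for large $\omega$, the function $f_+$ has the sign of $h_+$ on the sides $h_+=\pm\delta_2$, and $f_-$ has the sign of $h_-$ on the sides $r=r_0\pm\delta_1$. By the Poincar\'e--Miranda theorem, $f_+$ and $f_-$ have a common zero. We fix these parameters, and with them $Z^0$.

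Both solutions are then stopped only at $t=T$. Integrating the second relation in \eqref{win} gives $\int(\varphi_\pm-\varphi)\,d\sigma\lesssim1$. Since also $|I|\lesssim\omega^{-1}$,
\begin{equation}\label{settle}
\int_0^T|s(t)\mp1|\,dt\lesssim\omega^{-1},
\end{equation}
with a constant independent of $\omega$.

\smallskip
\emph{Step 4: conclusion.} For $\eta=\eta'_\pm(r)$, the background in the first equation of \eqref{lim} has the law of $\sqrt g\,\Xi_0+\eps\xi(s(t),r)$ plus an independent term of size $O(\eps')$. By \eqref{settle}, its distance from $\eta^\pm$ in $L^2([0,T]\times\Omega)$ is $O(\delta_1+\eps')+o(1)$ as $\omega\to\infty$. By Lemma \ref{stab}, we may therefore assume that $u^{\eta'_\pm(r)}$ is as close to $u^\pm$ in $\mathcal Z^q_T$ as we wish.

We have $|Z^0|^2=g-g'+3\eps^2<4g$. Apply Proposition \ref{real} with
\[\mathcal K=\big\{\sqrt{g'}\,\Xi_0'+\eps'\xi'(\pm1,\tilde r):|\tilde r|\le\tfrac18\big\}.\]
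Then $\|\phi_k\|_2+4\sqrt{g'}\le R_0$, and the law of $\phi_k$ tends to $\rho_0'(r)$. By \eqref{nd2} and Lemmas \ref{bal}(3) and \ref{small}, the triple $(\phi_k,g',\eps')$ is admissible for large $k$, provided $\eps'$ was chosen small enough. Moreover $r_*(\phi_k,g',\eps')\to r'(r)$, so its two backgrounds converge in $\mathcal K$ to $\eta'_\pm(r)$. Since $u^\eta$ is continuous in $\eta$, Proposition \ref{real} gives both estimates for $\phi'=\phi_k$ with $k$ large.
\end{proof}

\subsection{Non-uniqueness in $L^2$}
\begin{proof}[{\bf Proof of Theorem \ref{mt}}]
Let $\phi\in\mathcal O$ be a non-zero trigonometric polynomial, and fix $R_0\in(\|\phi\|_2,m_0)$. Take an admissible triple $(\phi,g,\eps)$ from Lemma \ref{start}, with solutions $U_0^\pm$. Choose $t_0\in(0,T]$ such that
\[c_0=|\langle U_0^+(t_0)-U_0^-(t_0),\phi\rangle|>0.\]
Let $q_n\uparrow p$. Apply Proposition \ref{step} repeatedly, with $q=q_n$, $\chi=\phi$ and $\delta=2^{-n-3}c_0$ at step $n\ge0$. We obtain admissible triples $(\phi_n,4^{-n}g,\eps_n)$ whose solutions, suitably labelled $U_n^\pm$, satisfy
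\[\|\phi_{n+1}-\phi_n\|_2\le2^{1-n}\sqrt g,\qquad\|U^\pm_{n+1}-U^\pm_n\|_{\mathcal Z_T^{q_n}}\le C2^{-n}\sqrt g.\]
So $\phi_n\to u_0$ in $L^2$, with $\|u_0-\phi\|_2\le4\sqrt g$ and $\|u_0\|_2\le R_0$. Also $U_n^\pm\to u^\pm$ in $\mathcal Z^q_T$ for every $q<p$, and
\[u^+(0)=u^-(0)=u_0,\qquad|\langle u^+(t_0)-u^-(t_0),\phi\rangle|\ge c_0/2.\]

It remains to remove the backgrounds. Fix $n$ and a sign. Consider \eqref{lim} with datum $\phi_n$, $\eta=0$, $\Lambda=1$, and $Z^0\cdot G$ equal to the background of $U_n^\pm$. In the reduction \eqref{ham} this is an equilibrium, namely $I=0$ and $\varphi\in\{0,\pi\}$. So the law of $Z\cdot G$ is constant in time, and the first component of the solution is $U_n^\pm$. Proposition \ref{real} with $\mathcal K=\{0\}$ gives a trigonometric polynomial $\phi_n^\pm\in\mathcal O$ such that
\[\|S\phi_n^\pm-U_n^\pm\|_{\mathcal Z_T^{q_n}}\le C2^{-n}\sqrt g.\]
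Thus $\phi_n^\pm\to u_0$ in $L^2$, and $S\phi_n^\pm\to u^\pm$ in every $\mathcal Z^q_T$. Taking $q\ge p-1$, we may pass to the limit in the equation and in the conservation of mass. Since $\phi$ was arbitrary and $g$ can be arbitrarily small, the data $u_0$ are dense in $\mathcal O$.
\end{proof}

\begin{proof}[{\bf Proof of Corollary \ref{cor}}]
Every non-empty open subset of $\mathcal O$ contains a datum $u_0$ as in Theorem \ref{mt}. The sequences $S\phi_n^+$ and $S\phi_n^-$ have different limits in distributions, so no extension of $S$ is continuous at $u_0$.
\end{proof}

\section*{Appendix}
\subsection*{The periodized Gaussian}
\begin{proof}[{\bf Proof of Lemma \ref{theta}}]
Removing the restriction $|n|\le N^2$ changes $\theta$ by $O(e^{-N})$, which we ignore. Let
\[\gamma(s,y)=e^{is\partial_y^2}e^{-y^2/2}=(1+2is)^{-1/2}e^{-y^2/(2+4is)}.\]
By Poisson summation, $\theta(s/N^2,y)=c_N'N^{1/2}\sum_{k\in\Z}\gamma(s,N(y+2\pi k))$, where $c_N'$ has a positive limit.

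Let $h,q$ be coprime. The operator $e^{2\pi i(h/q)\partial_y^2}$ is a linear combination of the $q$ translations by multiples of $2\pi/q$. Its coefficients are normalized Gauss sums. Each has modulus $0$ or $\mathsf g_q$, where $\mathsf g_q^2=1/q$ for odd $q$ and $\mathsf g_q^2=2/q$ for even $q$. By Dirichlet's theorem, every $\tau$ can be written as
\[\tau=2\pi h/q+s/N^2,\qquad q\le N,\quad|s|\le2\pi N/q.\]
Then $\theta(\tau)$ is a sum of Gaussians of width $O(\langle s\rangle/N)=O(1/q)$ at spacing $2\pi/q$. Hence
\begin{equation}\tag{A1}\label{weyl}
\Theta(\tau)^2\lesssim\frac N{q\langle s\rangle}.
\end{equation}
It follows that $|\{\Theta>\lambda\}|\lesssim\sum_{q\lesssim N/\lambda^2}qN^{-2}\cdot N/(q\lambda^2)\lesssim\lambda^{-4}$.

Fix $R\ge2$. Let $\mathfrak M$ be the union of the arcs with $q\le N^{1-1/R}$ and $|s|\le R$. These arcs are disjoint for large $N$. Since $\|F(\vartheta(\tau))\|_2\le\Theta(\tau)^4$, \eqref{weyl} shows that the complement of $\mathfrak M$ contributes $O(R^{-1}\log N)$ to the integral in the lemma.

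Let $\boldsymbol\gamma=\gamma^{\otimes d}$ and $\mathcal Pf(y)=(c_N')^dN^{d/2}\sum_{k\in\Z^d}f(N(y+2\pi k))$. On an arc of $\mathfrak M$, the width of the Gaussians is smaller than their spacing by a power of $N$, and their non-zero coefficients all have modulus $\mathsf g_q^d$. Therefore
\[F(\vartheta(\tau))=(c_N'\mathsf g_q)^4N^2\,e^{2\pi i(h/q)\Delta}\,\mathcal P\big[F(\boldsymbol\gamma(s))\big]+O_R(N^{-1}).\]
Summing over the arcs,
\[\int_{\mathfrak M}e^{-i\tau\Delta}F(\vartheta(\tau))\,d\tau=\ell\,\mathcal Pf_R+O_R(1),\qquad f_R=\int_{-R}^Re^{-is\Delta}F(\boldsymbol\gamma(s))\,ds,\]
where $\ell=(2\pi)^{-1}\sum_{h/q}(c_N'\mathsf g_q)^4\sim\log N$, uniformly in $R\ge2$.

We have $\|f_R-f_\infty\|_{L^2(\R^d)}\lesssim1/R$. Moreover $f_\infty=c\,\boldsymbol\gamma(0)$ with $c>0$. This is the known fact that Gaussians are critical points of the Strichartz functional \cite{CQ}. To see it, let $\mathsf H$ be a Hermite function of total degree $k$. The explicit formula for $e^{is\Delta}\mathsf H$ gives
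\[\langle f_\infty,\mathsf H\rangle=\langle F(\boldsymbol\gamma(0)),\mathsf H\rangle\int_\R\frac{e^{ik\arctan2s}}{1+4s^2}\,ds.\]
The first factor vanishes for odd $k$, and the second for even $k>0$.

Finally, $\vartheta(0)=\mathcal P\boldsymbol\gamma(0)$, and $\limsup_N\|\mathcal Pf\|_{L^2(\T^d)}\lesssim\|f\|_{L^2(\R^d)}$ for Schwartz functions $f$. So for large $N$,
\[\Big\|\int_\T e^{-i\tau\Delta}F(\vartheta(\tau))\,d\tau-c\,\ell\,\vartheta(0)\Big\|_2\lesssim R^{-1}\log N.\]
Pairing with $\vartheta(0)$ gives $|\lambda_N-c\ell|\lesssim R^{-1}\log N$. As $R$ is arbitrary, the lemma follows.
\end{proof}

\end{document}
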